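\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rt}{R\langle\tau\rangle}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[Gromov's ellipticity of complete intersections]{Gromov's ellipticity of complete intersections of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
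\thanks{2020 \emph{Mathematics Subject Classification} Primary 14M10, 14M20, 14J70; Secondary 32Q56}
\keywords{Gromov ellipticity, spray, complete intersection, rational curve}

\begin{abstract}
We prove that a smooth complete intersection is algebraically elliptic in the sense of Gromov as soon as its dimension is large compared with its degree.
\end{abstract}
\maketitle

\section{Introduction}\label{int}

We work over an algebraically closed field $\bk$ of characteristic zero. Sprays and ellipticity are understood in the algebraic sense (see \cite{Zai24} for a survey and \cite{For17} for the holomorphic theory). An elliptic variety is dominated by a fiber of its spray and is therefore unirational. Gromov \cite[Section 3.5]{Gro89} asked whether the converse holds for smooth complete varieties (see also \cite[Question 4.1]{Zai24}). Two of the main results in this direction are the following.

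\begin{thm}[\cite{Ban24}, \cite{Kal26}]\label{int.t1}
Smooth complete retract rational varieties are elliptic.
\end{thm}

\begin{thm}[\cite{KZ24}, \cite{DKZ26a}]\label{int.t2}
Let $X$ be a smooth cubic hypersurface or a smooth quartic double space of dimension at least $2$. Then $X$ is elliptic. So are the punctured affine cones over $X$ and the complements in $X$ to closed subsets of codimension at least $2$.
\end{thm}

Ellipticity is also known for several families of varieties with conic or quadric fibrations (e.g., \cite{DKZ26b}, \cite{Zai26}). Beyond the retract rational case the sprays come from such fibrations or from birational involutions, and no such structure is known on a general hypersurface of higher degree. On the other hand, hypersurfaces and complete intersections of any degree become unirational in large dimension. For general members this goes back to Morin and Predonzan (see \cite{PS92}), and for all smooth ones it is proved in \cite{HMP98}, \cite{BR21} and \cite{ER24}. Thus, a basic case of Gromov's question is the following.\\

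{\bf Question 1.} {\em Is a smooth complete intersection of a given multidegree elliptic when its dimension is large enough?}\\

To our knowledge the answer was not known for hypersurfaces of any degree $d\ge 4$. Over $\mathbb{C}$ these varieties are Oka \cite[Theorem 1.10]{ADGWX26}, but this does not produce algebraic sprays. Neither is unirationality known to produce even a rational spray \cite{KM26}. We give a positive answer for all multidegrees.

\begin{thm}\label{int.t3}
For every $\bd=(d_1,\ldots,d_r)$ there is a number $N(\bd)$ such that every smooth complete intersection $X$ of multidegree $\bd$ and dimension at least $N(\bd)$ is elliptic. Furthermore, for every closed $Z\subset X$ of codimension at least $2$ both $X\setminus Z$ and the punctured affine cone over it are elliptic.
\end{thm}

This is a special case of Theorem \ref{main.t1}, which allows singularities in large codimension. Consequently, all smooth projective varieties of a given degree and all smooth cyclic covers of $\PP^n$ with a branch divisor of a given degree are elliptic in large dimension (Corollaries \ref{main.c1} and \ref{main.c2}). The number $N(\bd)$ is given by a recursion and is much larger than the known bounds for unirationality. Gromov's question for arbitrary unirational varieties remains open.

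Let us describe the idea of the proof. To get a spray near a point with local ring $R$ it suffices to find a complete rational curve which is defined over $R$ and passes through the tautological $R$-point. Such curves exist over a finite \'etale extension of $R$ (Section \ref{tee}). As in Koll\'ar's paper \cite{Kol99}, their conjugates can be used as the teeth of a comb over $R$, and this comb can be smoothed over the ring of power series $R[[\delta]]$. The difficulty is that a power series cannot be evaluated at a unit of $R$.

We truncate the series and compensate the error by adding to the curve a multiple of an unknown vector $v$ (Section \ref{red}). This imposes many equations on $v$, but the number of equations of the highest degree does not grow. Moreover, one of them can be omitted. The curve then leaves the corresponding hypersurface, but it meets it in a single residual point, which is necessarily rational. Induction on the multidegree now yields a lifting theorem over $R$, and a second application of the same construction turns it into complete curves (Section \ref{lif}). The induction requires the starting point to be sufficiently general, whereas a spray must dominate everywhere. In Section \ref{pol} we show that every smooth point becomes general in this sense after a polynomial substitution of bounded degree. The proof is completed in Section \ref{main}.

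Induction on the multidegree is classical (see \cite{Bra45} and \cite{PS92}). Cheng \cite{Che25} combines it with residual points of highly tangent lines to prove unirationality over $\bk$. Over number fields, rational curves on complete intersections of large dimension are constructed in \cite{Zha26}.

\section{Preliminaries}\label{pre}

\begin{defi}\label{pre.d1}
A \emph{spray} on a smooth variety $Y$ is a vector bundle $p\colon E\to Y$ with a morphism $s\colon E\to Y$ that agrees with $p$ on the zero section. The variety $Y$ is \emph{elliptic} if it has a spray whose restriction to each fiber of $p$ is a submersion at the origin. A \emph{local spray} near $y\in Y$ is a morphism $s\colon U\times\A^1\to Y$, where $U$ is a neighborhood of $y$ and $s(u,0)=u$ for all $u\in U$. Its \emph{velocity} at $y$ is the vector $\partial_ts(y,0)\in T_yY$.
\end{defi}

The next fact combines Gromov's localization lemma \cite[3.5.B]{Gro89} with the equivalence of ellipticity and subellipticity \cite{KZ23a}. It is stated in this form in \cite[Lemma 2.5]{KZ24} and \cite[Lemma 2.1]{DKZ26a}.

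\begin{prop}\label{pre.p1}
A smooth variety $Y$ is elliptic provided that for each $y\in Y$ the velocities of the local sprays near $y$ span $T_yY$.
\end{prop}

This implies a local version of L\'arusson's observation on retracts (see \cite[Section 6]{Kal24}).

\begin{cor}\label{pre.c1}
Let $\varphi\colon Y'\to Y$ be a morphism of smooth varieties which has a section over a neighborhood of each point of $Y$. If $Y'$ is elliptic, then $Y$ is elliptic.
\end{cor}

\begin{proof}
Let $(E,p,s)$ be a spray that makes $Y'$ elliptic and let $\iota\colon U\to Y'$ be a section with $\iota^*E$ trivial. Since $\dd\varphi$ is surjective along $\iota(U)$, the morphism $\iota^*E\to Y$ induced by $\varphi\circ s$ is a submersion at the origin of each fiber. Restrict it to the coordinate lines and apply Proposition \ref{pre.p1}.
\end{proof}

We also need two standard dimension estimates. They will be used in the manner of Birch \cite{Bir62}.

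\begin{lem}\label{pre.l1}
{\rm (1)} Give the coordinates of $\A^n$ positive integer weights. If $\Theta_0$ is the component of highest weight of a vector-valued polynomial $\Theta\neq0$, then $\dim\{\Theta=0\}\le\dim\{\Theta_0=0\}$.

{\rm (2)} If $K\subset\A^n$ is a closed cone and $L$ is a linear subspace, then $\codim_{\A^n}K\ge\codim_L(K\cap L)$.
\end{lem}

\begin{proof}
Contract $\{\Theta=0\}$ towards the origin by the weighted action of $\mathbb{G}_m$. The flat limit has the same dimension and lies in $\{\Theta_0=0\}$, which gives (1). Statement (2) holds since every component of $K$ meets $L$ at the origin.
\end{proof}

\begin{nota}\label{pre.n1}
Throughout the paper $R$ is the local ring of a closed point of a variety. A bar denotes reduction modulo its maximal ideal. By $\Rt$ we denote the local ring of fractions $g_1/g_2$, where $g_1,g_2\in R[\tau]$ and $g_2(0)\in R^\times$. A \emph{system of type} $\bd=(d_1,\ldots,d_r)$ is a collection $P=(P_1,\ldots,P_r)$ of forms of degrees $d_i\ge1$ over $R$. The number $n$ of variables is not a part of the type.
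\end{nota}

\begin{defi}\label{pre.d2}
A sequence $v_0,\ldots,v_N\in\bk^n$ is \emph{regular} for a system $P$ if the linear map
\[
\bk^n\to\bigoplus_{i=1}^r\bk[s_0,\ldots,s_N]_{d_i-1},\qquad
\xi\mapsto \dd\bar P(s_0v_0+\ldots+s_Nv_N)\,\xi
\]
is surjective. A point $x\in R^n$ is \emph{$N$-regular} if $\bar x,v_1,\ldots,v_N$ is a regular sequence for some $v_1,\ldots,v_N$.
\end{defi}

Regularity is an open condition, so in the last definition one can take general $v_1,\ldots,v_N$. A subsequence of a regular sequence is regular. We shall often put $s_0=1$ and replace forms of degree $d_i-1$ by polynomials of degree at most $d_i-1$. The condition can be viewed as a pointed infinitesimal analogue of the universality of polynomials of high rank \cite{KaZi20}.

\section{Conjugate teeth}\label{tee}

The following notation is fixed in Sections \ref{tee}--\ref{lif}.

\begin{nota}\label{tee.n1}
(1) Let $P$ be a system of type $\bd$, let $x\in R^n$, and let $b\ge1$ be an integer. Let $c=(c_1,\ldots,c_r)\in R[\eta]^r$ be such that
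\[
c(0)=P(x)\quad\text{and}\quad\deg c_i\le bd_i .
\]
Put $d=\max d_i$, $\kappa=b\sum d_i$ and $h=2\kappa+b$.

(2) By $\cZ_n\simeq\A^{nb}$ we denote the space of polynomials $z(\eta)=z_1\eta+\ldots+z_b\eta^b$ with $z_l\in\A^n$. We fix a closed subset $B\subset\cZ_n$ over $\bk$ of codimension greater than $\kappa$. It may be empty.

(3) For a polynomial map $f\colon\A^h\to\A^r$ with $\deg f_i\le d_i$ we let
\[
\Phi_f\colon\cZ_h\to\A^\kappa,\qquad z\mapsto f(z(\eta))-f(0).
\]
Here the coordinates of $\A^\kappa$ are the coefficients of $\eta^j$, $1\le j\le bd_i$, in the $i$-th entry. If $z_l$ has weight $l$, then the coefficient of $\eta^j$ is homogeneous of weight $j$.
\end{nota}

\begin{lem}\label{tee.l1}
For a general $f$ over $\bk$ with a given value $f(0)$ the critical locus of $\Phi_f$ has codimension greater than $\kappa$ in $\cZ_h$. The same is true of $\{z\in\cZ_h: Vz\in B\}$ for a general linear map $V\colon\bk^h\to\bk^n$.
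\end{lem}

\begin{proof}
The locus where $z_1,\ldots,z_b$ are linearly dependent has codimension $h-b+1>\kappa$. Hence, by a dimension count for the incidence varieties, it suffices to fix $z$ with independent coefficients and to show that the bad $f$ (resp.\ $V$) form a set of codimension greater than $\kappa$. For $V$ this is clear, since $V\mapsto Vz$ is a linear surjection onto $\cZ_n$.

Choose linear coordinates in which $z(\eta)=(\eta,\ldots,\eta^b,0,\ldots,0)$. Consider the $2\kappa$ vectors $\partial_af(z(\eta))$, $b<a\le h$, in the space $W=\bigoplus_i\bk[\eta]_{\le b(d_i-1)}$. They depend linearly on $f$ and can be prescribed arbitrarily. Thus, they span $W$ for all $f$ outside a set of codimension $2\kappa-\dim W+1>\kappa$. If they span $W$, then the image of $\dd\Phi_f(z)$ contains $\eta W+\ldots+\eta^bW$, which is the whole target.
\end{proof}

\begin{prop}\label{tee.p1}
Let $x$ be $h$-regular, let $V$ be the matrix with general columns $v_1,\ldots,v_h\in\bk^n$, and let $f(w)=P(x+Vw)$. Then there exist a monic $Q\in R[t]$, whose degree $q$ depends only on $\bd$ and $b$, and a point $z\in\cZ_h(R')$ over $R'=R[t]/(Q)$ such that

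{\rm (i)} $\bar Q$ has simple roots and $\bar Q(0)\bar Q'(0)\ne0$;

{\rm (ii)} $f(z(\eta))=c(\eta)$;

{\rm (iii)} the values $\bar z^{(1)},\ldots,\bar z^{(q)}$ of $z$ at the maximal ideals of $R'$ are not critical points of $\Phi_{\bar f}$, and $V\bar z^{(j)}\notin B$ for all $j$.
\end{prop}

\begin{proof}
The differential of the map $(v_1,\ldots,v_h)\mapsto\bar f$ sends $(\xi_1,\ldots,\xi_h)$ to $\sum_aw_a\,\dd\bar P(\bar x+Vw)\xi_a$. By regularity this map dominates the space of all $\bar f$ with $\bar f(0)=\bar c(0)$. Hence, Lemma \ref{tee.l1} applies, and the union $K\subset\cZ_h$ of the two loci considered there has codimension greater than $\kappa$. A component of a fiber of $\Phi_{\bar f}$ has codimension at most $\kappa$. So it is not contained in $K$ and its codimension is exactly $\kappa$.

In particular, this applies to the weighted cone $\Phi_{\bar f}^{-1}(0)$. Raise each coordinate of $z_l$ to the power $b!/l$ and let $\Psi$ consist of $hb-\kappa$ general linear combinations of all these powers. Then $(\Phi_{\bar f},\Psi)$ is a homogeneous system of parameters of the graded polynomial ring $\bk[\cZ_h]$. Therefore, $\bk[\cZ_h]$ is a free module over $\bk[\Phi_{\bar f},\Psi]$ with a homogeneous basis. Its rank $q$ is determined by the weights, that is, by $\bd$ and $b$. Nakayama's lemma, applied in each weight, shows that the same elements form a basis of $R[\cZ_h]$ over the polynomial ring $R[\Phi_f,\Psi]$.

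Thus, for $\psi\in\bk^{hb-\kappa}$ the equations
\[
\Phi_f(z)=c-c(0),\qquad\Psi(z)=\psi
\]
define an $R$-algebra $R'$ which is free of rank $q$. The tautological point $z\in\cZ_h(R')$ satisfies (ii). Let $\psi$ be general. Then the closed fiber of $\operatorname{Spec}R'$ misses $K$, because $\dim K<hb-\kappa$. This gives (iii). The closed fiber is reduced by generic smoothness, applied to the restriction of $\Psi$ to the smooth scheme $\Phi_{\bar f}^{-1}(\bar c-\bar c(0))\setminus K$.

Take $\theta\in R'$ with distinct values at the $q$ points of the closed fiber. By Nakayama's lemma $R'\simeq R[t]/(Q)$, where $Q$ is the characteristic polynomial of $\theta$. Adding a general constant to $\theta$ we get (i).
\end{proof}

\section{Reduction of degrees}\label{red}

In this section we suppose that $d_1=d\ge2$ and keep the assumptions and the notation of Proposition \ref{tee.p1}.

\begin{nota}\label{red.n1}
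Let $A=R[\delta]$ and let $\theta$ be the class of $t$ in $R'$. For a polynomial $\zeta\in\eta R'[\delta][\eta]$ put
\[
[\zeta]=\Tr_{R'/R}\,\zeta\Big(\frac{\delta}{t-\theta}\Big)\in A[t,1/Q].
\]
For vectors this operation is applied entrywise. For $a\ge1$ consider the $A$-modules
\[
L_a=\{[\zeta]:\deg_\eta\zeta\le a\},\qquad
M_a=\{G/Q^a: G\in A[t],\ \deg_tG<aq\}.
\]
Clearly, $M_aM_{a'}\subset M_{a+a'}$.
\end{nota}

The next lemma expresses the fact that the $t$-line degenerates to a union of $q$ conjugate lines as $\delta\to0$.

\begin{lem}\label{red.l1}
{\rm (1)} One has $\delta^aM_a\subset L_a\subset\delta M_a$.

{\rm (2)} If $\deg_\eta\zeta\le a$ and $\deg_\eta\zeta'\le a'$, then $[\zeta][\zeta']-[\zeta\zeta']\in\delta L_{a+a'}$.
\end{lem}

\begin{proof}
Both statements can be checked after a faithfully flat extension of $R$. So we can suppose that $Q=\prod(t-\theta_j)$, where the differences $\theta_j-\theta_l$, $j\ne l$, are units. By the partial fraction decomposition $M_a$ has the basis $(t-\theta_j)^{-i}$, where $1\le j\le q$ and $1\le i\le a$. The module $L_a$ has the basis $\eps_j^i$, where $\eps_j=\delta/(t-\theta_j)$. This gives (1). For $j\neq l$ one has
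\begin{equation}\label{red.eq1}
(\theta_j-\theta_l)\,\eps_j\eps_l=\delta(\eps_j-\eps_l).
\end{equation}
By induction on $i+i'$ we get $\eps_j^i\eps_l^{i'}\in\delta L_{i+i'}$ for $i,i'\ge1$, which implies (2).
\end{proof}

\begin{nota}\label{red.n2}
Put
\[
m=bq,\qquad p=h+m,\qquad\nu=(b+1)d+1,\qquad b^\sharp=d^m(\nu+b).
\]
These numbers depend only on $\bd$ and $b$. Let
\[
\eps=[\eta]=\delta\,\frac{Q'(t)}{Q(t)}\qquad\text{and}\qquad\lambda=\frac{\delta^{b+1}}{Q(t)^b}.
\]
By Lemma \ref{red.l1}(1) we have $\lambda t^a\in\delta L_b$ for $0\le a<m$. Fix additional vectors $v_{h+1},\ldots,v_p,u\in\bk^n$. For $w\in L_b^h$ and a vector $v$ put
\[
\sigma=(w_1,\ldots,w_h,\lambda,\lambda t,\ldots,\lambda t^{m-1}),\qquad
C(w,v)=x+\sum_{a=1}^p\sigma_av_a+\lambda v .
\]
Finally, fix $\chi\in\{0,1\}$ and define the error term
\[
E(w)=P(C(w,u))-c(\eps)-\chi\lambda^dt\cdot(1,0,\ldots,0).
\]
By Lemma \ref{red.l1} it belongs to $\mathbf L=\bigoplus_iL_{bd_i}$.
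\end{nota}

\begin{lem}\label{red.l2}
There is $w\in[z]+\delta L_b^h$ such that for every $i$ one has
\[
E_i(w)=\delta^\nu G_i/Q^{bd_i},\quad\text{where }G_i\in A[t],\quad\deg_tG_i\le m(d_i-1),
\]
and $\deg_\delta E_i(w)\le b^\sharp$.
\end{lem}

\begin{proof}
First we smooth the comb to order $\nu$. The functions $\lambda t^a$ lie in $\delta L_b$, and $\lambda^dt\in\delta L_{bd}$. Hence, Lemma \ref{red.l1}(2) gives
\[
E([z])\equiv[f(z(\eta))-c(\eta)]=0\pmod{\delta\mathbf L}.
\]
Suppose that $w\in[z]+\delta L_b^h$ and $E(w)\in\delta^j\mathbf L$ for some $j\ge1$. Write $E(w)\equiv\delta^j[g]$ modulo $\delta^{j+1}\mathbf L$, where $g_i\in\eta R'[\eta]$ has degree at most $bd_i$. By Proposition \ref{tee.p1}(iii) the map $\dd\Phi_f(z)$ is surjective over $R'$. So there is $\zeta\in\cZ_h(R')$ with $\dd f(z(\eta))\,\zeta(\eta)=-g(\eta)$. By Taylor's formula and Lemma \ref{red.l1}(2)
\[
E(w+\delta^j[\zeta])\equiv E(w)+\delta^j[\dd f(z)\zeta]\equiv0\pmod{\delta^{j+1}\mathbf L}.
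\]
After $\nu-1$ steps we get $E(w)\in\delta^\nu\mathbf L\subset\delta^\nu\mathbf M$, where $\mathbf M=\bigoplus_iM_{bd_i}$. At this stage $\deg_\delta w\le\nu+b$.

Next we make the error vanish to order $m$ at $t=\infty$. The coefficients of $\eta$ in $\Phi_f(z)$ form the vector $\dd f(0)z_1$. Therefore, $\dd f(0)$ has a right inverse $J$ over $R$. Every element of $\mathbf M$ is $O(t^{-1})$. Suppose that
\[
E(w)=gt^{-l}+O(t^{-l-1}),\quad\text{where }1\le l<m\text{ and }g\in\delta^\nu A^r.
\]
Replace $w$ by $w-Jg\cdot t^{m-l}/Q^b$. The correction lies in $\delta^\nu M_b^h\subset\delta L_b^h$. So $w$ stays in $[z]+\delta L_b^h$ and $E(w)$ stays in $\delta^\nu\mathbf M$. Since $C(w,u)=x+O(t^{-1})$, the new error is $O(t^{-l-1})$. After $m-1$ steps $E(w)=O(t^{-m})$, which is the required bound for $\deg_tG_i$.

It remains to note that if $\deg_\delta w\le\Delta$ with $\Delta\ge b+1$, then $\deg_\delta E(w)\le d\Delta$. Hence, each of the last $m-1$ steps multiplies the bound for $\deg_\delta w$ by at most $d$, and the final error has degree at most $d^m(\nu+b)$ in $\delta$.
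\end{proof}

From now on $w$ is as in Lemma \ref{red.l2}.

\begin{lem}\label{red.l3}
One has $E_i(w)=-\lambda\sum_{|\alpha|\le d_i-1}g_{i\alpha}\sigma^\alpha$ for some polynomials $g_{i\alpha}\in\delta R[\delta]$ of degree at most $b^\sharp$.
\end{lem}

\begin{proof}
The polynomials $Q^b,1,t,\ldots,t^{m-1}$ form a basis of $R[t]_{\le m}$. So the monomials of degree $d_i-1$ in them span $R[t]_{\le m(d_i-1)}$. Apply this to the coefficient of each power of $\delta$ in $G_i$. We see that $G_i/Q^{b(d_i-1)}$ is a polynomial over $A$ of degree at most $d_i-1$ in the functions $t^a/Q^b=\delta^{-b-1}\sigma_{h+1+a}$, $0\le a<m$. The statement follows, since $E_i(w)=\lambda\,\delta^{\nu-b-1}G_i/Q^{b(d_i-1)}$ and $\nu>(b+1)d_i$.
\end{proof}

\begin{defi}\label{red.d1}
Consider the expansion
\begin{equation}\label{red.eq2}
P_i\Big(x+\sum_{a=1}^ps_av_a+v\Big)=\sum_{|\alpha|+j\le d_i}s^\alpha P_{i\alpha j}(v),
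\end{equation}
where $P_{i\alpha j}$ is a form of degree $j$ in $v$. For $\chi=0$ the \emph{derived system} $P^\sharp$ consists of all $P_{i\alpha j}$ with $j\ge1$. For $\chi=1$ we omit from this list the form $P_{1,0,d}=P_1$. Define $c^\sharp(\delta)$, with the same set of indices, by
\[
c^\sharp_{i\alpha1}=P_{i\alpha1}(u)+g_{i\alpha}(\delta)\qquad\text{and}\qquad
c^\sharp_{i\alpha j}=P_{i\alpha j}(u)\ \text{ for }j\ge2.
\]
The type $\bd^\sharp$ of $P^\sharp$ depends only on $\bd$, $b$ and $\chi$. By Lemma \ref{red.l3} the collection $(P^\sharp,u,b^\sharp,c^\sharp)$ satisfies the conditions of Notation \ref{tee.n1}(1).
\end{defi}

\begin{prop}\label{red.p1}
{\rm (1)} If $x$ is $(p+1+N)$-regular for $P$ and $v_1,\ldots,v_p,u$ are general, then $u$ is $N$-regular for $P^\sharp$.

{\rm (2)} Let $A'$ be an $A$-algebra and let $v\in(A')^n$ satisfy $P^\sharp(v)=c^\sharp(\delta)$. Then over $A'[t,1/Q]$ one has
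\begin{equation}\label{red.eq3}
P(C(w,v))=c(\eps)+\chi\lambda^d\big(t+P_1(v)-P_1(u)\big)\cdot(1,0,\ldots,0).
\end{equation}
\end{prop}

\begin{proof}
Put $u_0=u$ and choose $u_1,\ldots,u_N$ so that $\bar x,v_1,\ldots,v_p,u_0,\ldots,u_N$ is regular for $P$. Differentiation of Formula \eqref{red.eq2} with respect to $v$ gives
\[
\dd\bar P_i\Big(\bar x+\sum_as_av_a+\sum_ls_l'u_l\Big)\xi
=\sum_{\alpha,\ j\ge1}s^\alpha\,\dd\bar P_{i\alpha j}\Big(\sum_ls_l'u_l\Big)\xi .
\]
By a choice of $\xi$ the left-hand sides can be made arbitrary polynomials in $(s,s')$ of degrees at most $d_i-1$. On the right, the factor with indices $i,\alpha,j$ is the part of degree $j-1$ in $s'$ of the coefficient of $s^\alpha$. Thus, these forms can be prescribed arbitrarily and independently, which proves (1).

By Formula \eqref{red.eq2} we have also
\[
P_i(C(w,v))-P_i(C(w,u))=\sum_{\alpha,\ j\ge1}\sigma^\alpha\lambda^j\big(P_{i\alpha j}(v)-P_{i\alpha j}(u)\big).
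\]
The terms with $j=1$ add up to $-E_i(w)$ by Lemma \ref{red.l3}. The terms with $j\ge2$ vanish, except for $\lambda^d(P_1(v)-P_1(u))$ in the case $i=\chi=1$. Now (2) follows from the definition of $E(w)$.
\end{proof}

\section{Lifting of curves}\label{lif}

We apply Proposition \ref{red.p1} twice, first with $\chi=1$ and then with $\chi=0$.

\begin{thm}\label{lif.t1}
There is a number $N_1(\bd,b)$, depending only on $\bd$ and $b$, with the following property. Let $P$, $x$ and $c$ be as in Notation \ref{tee.n1}{\rm(1)} and let $x$ be $N_1(\bd,b)$-regular. Then there are $y\in\Rt^n$ and $\eta_0\in\tau\Rt^\times$ such that
\[
y(0)=x\qquad\text{and}\qquad P(y)=c(\eta_0).
\]
\end{thm}

\begin{proof}
We use lexicographic induction on the pair $(d,\#\{i:d_i=d\})$. All values of $b$ and all types with a given pair are treated simultaneously. If $d=1$, then $0$-regularity means that the linear map $P$ has a right inverse $J$. So we can put $N_1=0$, $\eta_0=\tau$ and $y=x+J(c(\tau)-c(0))$.

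Let $d\ge2$. We can suppose that $d_1=d$. Use the construction of Section \ref{red} with $B=\emptyset$ and $\chi=1$. The derived system has no forms of degree greater than $d$. Its forms of degree $d$ are the $P_i$ with $d_i=d$ and $i\ne1$. Hence, the induction assumption applies to $\bd^\sharp$, and we put
\[
N_1(\bd,b)=p+1+N_1(\bd^\sharp,b^\sharp).
\]
By Proposition \ref{red.p1}(1) we get $v\in\Rt^n$ and $\delta\in\tau\Rt^\times$ with $v(0)=u$ and $P^\sharp(v)=c^\sharp(\delta)$. This value of $\delta$ makes $\Rt$ an $A$-algebra, and Formula \eqref{red.eq3} holds.

Let $t_0=P_1(u)-P_1(v)\in\tau\Rt$. By Proposition \ref{tee.p1}(i) both $Q(t_0)$ and $Q'(t_0)$ are units. So we can substitute $t=t_0$ in Formula \eqref{red.eq3}, after which its last term disappears. We obtain $P(y)=c(\eta_0)$ for
\[
y=C(w,v)|_{t=t_0}\qquad\text{and}\qquad\eta_0=\delta\,Q'(t_0)/Q(t_0)\in\tau\Rt^\times.
\]
Since $\lambda$ and all $\sigma_a$ are divisible by $\delta$, we have $y(0)=x$.
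\end{proof}

\begin{prop}\label{lif.p1}
For every type $\bd$ with $d\ge2$ there is a number $N_2(\bd)$ with the following property. Let Notation \ref{tee.n1} hold with $b=1$, so that $\cZ_n=\A^n$, and let $x$ be $N_2(\bd)$-regular. Let $\Sigma\subset\A^n$ be a closed cone such that

{\rm($*$)} if $z\in\bk^n\setminus B$ and $\bar P(\bar x+\eta z)=\bar c(\eta)$, then $\alpha\bar x+\beta z\notin\Sigma$ for all $(\alpha,\beta)\in\bk^2\setminus\{0\}$.

Then there exist a monic $Q\in R[t]$ of degree $q\ge1$, a unit $\delta_0\in R^\times$ and a vector $\Gamma\in R[t_0,t_1]^n$ of forms of degree $q$ such that

{\rm (i)} $\Gamma(1,0)=x$ and $P\big(\Gamma(t,1)/Q(t)\big)=c\big(\delta_0Q'(t)/Q(t)\big)$;

{\rm (ii)} $\bar\Gamma(\A^2\setminus\{0\})\cap\Sigma=\emptyset$.
\end{prop}

\begin{proof}
Use the construction of Section \ref{red} with $\chi=0$ and put $N_2(\bd)=p+1+N_1(\bd^\sharp,b^\sharp)$. Theorem \ref{lif.t1} provides $v\in\Rt^n$ and $\delta\in\tau\Rt^\times$ with $P^\sharp(v)=c^\sharp(\delta)$. By Formula \eqref{red.eq3} the curve $C=C(w,v)$ satisfies $P(C)=c(\delta Q'/Q)$. The product $QC$ is a polynomial in $t$ of degree at most $q$ whose coefficient of $t^q$ is $x$. For a general $\tau_0\in\bk$ the denominators of $v$ and $\delta$ become units of $R$ at $\tau=\tau_0$, and $\delta_0=\delta(\tau_0)$ is a unit as well. Let $\Gamma$ be the homogenization of $QC|_{\tau=\tau_0}$ in degree $q$. Then (i) holds.

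Let $\theta_1,\ldots,\theta_q\in\bk$ be the roots of $\bar Q$. Recall that $w\in[z]+\delta L_1^h$ and $\lambda t^a\in\delta L_1$. Therefore,
\[
\bar C=\bar x+\sum_{j=1}^qz_j(\tau)\,\frac{\bar\delta(\tau)}{t-\theta_j},
\]
where $\bar\delta$ and the vectors $z_j$ are regular on a neighborhood $W$ of $0\in\A^1$ and $z_j(0)=V\bar z^{(j)}$. Consider the closed subset of $W\times\PP^q$ given by
\[
(\theta_j-\theta_l)Y_jY_l=\bar\delta(\tau)Y_0(Y_j-Y_l)\quad(1\le j<l\le q)
\]
and $Y_0\bar x+\sum_jY_jz_j(\tau)\in\Sigma$. For $\tau=0$ the equations say that at most one of $Y_1,\ldots,Y_q$ is nonzero. By Proposition \ref{tee.p1} condition ($*$) applies to each $z_j(0)$, so the fiber over $\tau=0$ is empty. Since $\PP^q$ is complete, the fiber over a general $\tau_0$ is empty too.

Homogenize the polynomials $Y_0=\bar Q$ and $Y_j=\bar\delta_0\bar Q/(t-\theta_j)$ in degree $q$. These binary forms have no common zeros on $\PP^1$ and satisfy the above equations by Formula \eqref{red.eq1}. As $\bar\Gamma=Y_0\bar x+\sum_jY_jz_j(\tau_0)$, we get (ii).
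\end{proof}

\section{Polynomial maps through a given point}\label{pol}

A point of a smooth hypersurface need not be $N$-regular, however large the dimension is. For instance, $N$-regularity forces the Hessian to have rank greater than $N$, while the Hessian of a Fermat form of degree at least $3$ has rank $2$ at some of its zeros. In this section we get around this obstacle.

\begin{nota}\label{pol.n1}
Let $e\ge2$, let $F=(F_i)$ be a system of forms on $\A^n$ over $\bk$ of degrees $d_i\le e$, and let $a\in\bk^n$. We suppose that for some $\varrho>0$

(a) the covectors $\dd F_i(a)$ are linearly independent;

(b) if $G$ is a nontrivial linear combination of forms $F_i$ of one and the same degree $k\ge2$, then $\codim\{\dd G=0\}\ge\varrho$.

For $N\ge1$ let $S=\bk[s_1,\ldots,s_N]$. Let $\cG_N$ be the affine space of polynomial maps $\gamma\colon\A^N\to\A^n$ of degree at most $e$ with $\gamma(0)=a$. We call $\gamma\in\cG_N$ \emph{good} if the linear map
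\[
(S_{\le e-2})^n\to\bigoplus_iS_{\le ed_i-2},\qquad g\mapsto\dd F(\gamma)\,g
\]
is surjective. By $\beta_N$ we denote the dimension of its target. It does not depend on $n$.
\end{nota}

\begin{lem}\label{pol.l1}
The maps that are not good form a closed subset of $\cG_N$ of codimension greater than $\varrho-\beta_N$.
\end{lem}

\begin{proof}
Let $\Lambda=(\Lambda_i)$ be a nonzero linear functional on the target. Up to a factor such functionals form a space of dimension $\beta_N-1$. So it suffices to show that the set $K_\Lambda$ of those $\gamma$ for which $\Lambda$ vanishes on the image has codimension at least $\varrho$. Extend $\Lambda_i$ by zero to monomials of degree greater than $ed_i-2$. Let $D$ be the largest degree of a monomial on which some $\Lambda_i$ is nonzero.

Suppose that $D\le e-2$ and let $s^\mu$ be such a monomial. For $g=s^\mu\xi$ with $\xi\in\bk^n$ we have $\Lambda(\dd F(\gamma)g)=\sum_i\Lambda_i(s^\mu)\,\dd F_i(a)\xi$. Hence, $K_\Lambda$ is empty by (a).

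Let $D\ge e-1$. Let $k$ be the largest $d_i$ for which $\Lambda_i$ is nonzero on a monomial of degree $D$, and fix this monomial. Then $k-1\le e-1\le D\le ek-2$. In particular, $k\ge2$, and the monomial can be written as
\begin{equation}\label{pol.eq1}
s^\mu s^{\alpha_1}\cdots s^{\alpha_{k-1}},\quad\text{where }|\mu|\le e-2\text{ and }1\le|\alpha_l|\le e.
\end{equation}
Write $\gamma=a+\sum_{1\le|\alpha|\le e}s^\alpha v_\alpha$. On $K_\Lambda$ the covector
\[
\Theta=\sum_i\Lambda_i\big(s^\mu\,\dd F_i(\gamma)\big)
\]
vanishes. It is a polynomial in the vectors $v_\alpha$. Let $\tilde F_i$ be the symmetric multilinear form associated with $F_i$. The multihomogeneous component of $\Theta$ corresponding to $v_{\omega_1},\ldots,v_{\omega_j}$ (with repetitions allowed) is a linear combination with positive integer coefficients of the covectors
\[
\Lambda_i(s^{\mu+\omega_1+\ldots+\omega_j})\,\tilde F_i(a,\ldots,a,v_{\omega_1},\ldots,v_{\omega_j},\,\cdot\,),\qquad d_i>j.
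\]
By the choice of $D$ and $k$ it vanishes if the pair $(\sum|\omega_l|,j)$ is lexicographically greater than $(D-|\mu|,k-1)$. If the two pairs are equal, then the component has the form
\begin{equation}\label{pol.eq2}
\tilde G(v_{\omega_1},\ldots,v_{\omega_{k-1}},\,\cdot\,),
\end{equation}
where $G$ is a linear combination of the $F_i$ of degree $k$. By Formula \eqref{pol.eq1} at least one of these combinations is nontrivial.

Apply Lemma \ref{pre.l1}(1) twice. First give $v_\alpha$ the weight $e|\alpha|+1$, which retains only the components \eqref{pol.eq2}. Then give the vectors $v_\alpha$ general positive weights, which retains one of them with a nontrivial $G$. Thus, $\dim K_\Lambda$ does not exceed the dimension of the zero locus of this component. This locus is a cone. It meets the diagonal, where all $v_\alpha$ coincide, along $\{\dd G=0\}$. By (b) and Lemma \ref{pre.l1}(2) its codimension is at least $\varrho$.
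\end{proof}

It is essential in the next statement that the degree of $H$ is independent of $N$.

\begin{prop}\label{pol.p1}
Suppose that $\cG_N$ contains a good map and let $x\in R^n$ be such that $\bar x=a$. Then there are a map $H\colon\A^{n'}_R\to\A^n_R$ given by forms of degree $e$ and a point $y\in\bk^{n'}$ such that

{\rm (i)} $H(y)=x$ and $y$ is $N$-regular for $F\circ H$;

{\rm (ii)} the morphism $\pi\colon\A^{n'}\to\cG_1$, $z\mapsto\bar H(y+\eta z)$, is smooth outside a linear subspace of codimension $N$.
\end{prop}

\begin{proof}
Let $\hat\gamma(s_0,\ldots,s_N)$ be the homogenization of a good map in degree $e$. As coordinates of $\A^{n'}$ take $s=(s_0,\ldots,s_N)$ and vectors $g_\mu\in\A^n$, one for each monomial $s^\mu$ of degree $e-1$ in $s_0,\ldots,s_N$. Put
\[
H(s,g)=\hat\gamma(s)+s_0^e(x-a)+\sum_\mu s^\mu g_\mu .
\]
Let $y_0,\ldots,y_N$ be the standard basis of the subspace $\{g=0\}$ and let $y=y_0$. Then $H(y)=x$. The derivative of $F\circ\bar H$ at $(s,0)$ in the direction $(0,g)$ is $\dd F(\hat\gamma(s))\sum s^\mu g_\mu$. Multiplying the surjection of Notation \ref{pol.n1} by $S_{\le1}$ we see that this is an arbitrary collection of forms of degrees $ed_i-1$. So $y_0,\ldots,y_N$ is a regular sequence for $F\circ H$, and we have (i).

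Let $z=(s,g)$, where $s_l\ne0$ for some $l\ge1$. Then $1+\eta s_0$ and $\eta s_l$ span $\bk[\eta]_{\le1}$. Hence, the monomials $(1+\eta s_0,\eta s_1,\ldots,\eta s_N)^\mu$ span $\bk[\eta]_{\le e-1}$. Thus, for such $s$ the map $g\mapsto\pi(s,g)$ is an affine surjection onto $\cG_1$, which implies (ii).
\end{proof}

\section{Main Theorem}\label{main}

A complete intersection is considered with the scheme structure given by its equations. We use the convention $\dim\emptyset=-1$ for subsets of a projective space. For a closed $Z\subset\PP^{n-1}$ we denote by $\hat Z\subset\A^n$ its affine cone, with the origin always included.

\begin{thm}\label{main.t1}
For every $\bd=(d_1,\ldots,d_r)$ there is a number $N(\bd)$ with the following property. Let $X\subset\PP^{n-1}$ be a complete intersection of multidegree $\bd$ such that $\dim X-\dim\Sing X\ge N(\bd)$. Let $Z\supset\Sing X$ be a closed subset of $X$ of codimension at least $2$. Then $Y=\hat X\setminus\hat Z$ and $X\setminus Z$ are elliptic.
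\end{thm}

\begin{nota}\label{main.n1}
Put $e=\max(2,d_1,\ldots,d_r)$ and $\kappa=e(d_1+\ldots+d_r+2)$. Let
\[
N_0=\max\big(\kappa+1,\ N_2(ed_1,\ldots,ed_r,e,e)\big)\qquad\text{and}\qquad N(\bd)=\kappa+\beta_{N_0},
\]
where $\beta_{N_0}$ is computed for the degrees $(d_1,\ldots,d_r,1,1)$. Let $X=\{F_1=\ldots=F_r=0\}$, $Z$ and $Y$ be as in Theorem \ref{main.t1}. Note that $X$ is connected and normal, so $Y$ is a smooth variety. Fix $a\in Y$ and linear forms $\ell_0,\ell_1$ on $\A^n$ such that
\begin{equation}\label{main.eq1}
\ell_0(a)=1,\qquad\ell_1(a)=0,\qquad\ell_1|_{T_aY}\ne0.
\end{equation}
Let $R=\mathcal O_{Y,a}$ and let $x\in R^n$ be the vector of coordinate functions, so that $\bar x=a$. Put
\[
F=(F_1,\ldots,F_r,\ell_0,\ell_1),\qquad
c(\eta)=\big(0,\ldots,0,\ \ell_0(x),\ \ell_1(x)+\eta+\eta^e\big).
\]
\end{nota}

\begin{lem}\label{main.l1}
The conditions of Notation \ref{pol.n1} hold with $\varrho=N(\bd)$.
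\end{lem}

\begin{proof}
Condition (a) follows from Formula \eqref{main.eq1}, since $a$ is a smooth point of $\hat X$ and $\dd F_i(a)a=0$ for $i\le r$. Let $G$ be as in (b). The cone $\{\dd G=0\}$ meets $\hat X$ inside the cone over $\Sing X$, whose codimension in $\A^n$ is at least $r+N(\bd)$. As $\hat X$ is cut out by $r$ forms, the codimension of $\{\dd G=0\}$ is at least $N(\bd)$.
\end{proof}

For $\gamma\in\cG_1$ denote by $\gamma(\infty)$ the coefficient of $\eta^e$ in $\gamma(\eta)$.

\begin{lem}\label{main.l2}
There is a closed subset $B_1\subset\cG_1$ of codimension greater than $\kappa$ such that every $\gamma\in\cG_1\setminus B_1$ with $F(\gamma(\eta))=\bar c(\eta)$ satisfies $\gamma(\eta_0)\notin\hat Z$ for all $\eta_0\in\PP^1$.
\end{lem}

\begin{proof}
By Lemma \ref{pol.l1} the maps that are not good form a set of codimension greater than $N(\bd)-\beta_1\ge\kappa$. Let $T$ be the scheme of good $\gamma\in\cG_1$ with $F(\gamma)=\bar c$. Recall that $\gamma(0)=a\notin\hat Z$.

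Fix $\eta_0\in\PP^1\setminus\{0\}$ and $a'\in\hat Z$. A tangent vector to $\{\gamma\in T:\gamma(\eta_0)=a'\}$ has the form $\eta(\eta-\eta_0)g$, or $\eta g$ if $\eta_0=\infty$, where $\deg g\le e-2$ and $\dd F(\gamma)g=0$. Since $\gamma$ is good, such $g$ form a space of dimension $n(e-1)-(\kappa-r-2)$.

If this subscheme of $T$ is not empty, then $(\ell_0(a'),\ell_1(a'))$ equals $(1,\eta_0+\eta_0^e)$, or $(0,1)$ if $\eta_0=\infty$. The pairs $(\eta_0,a')$ with this property map to $Z$ with finite fibers. So they form a set of dimension at most $\dim Z\le n-r-3$. Hence, the maps $\gamma\in T$ that meet $\hat Z$ form a constructible set of dimension at most
\[
n(e-1)-(\kappa-r-2)+(n-r-3)=ne-\kappa-1.
\]
As $\dim\cG_1=ne$, we can take for $B_1$ the union of its closure and the set of maps that are not good.
\end{proof}

\begin{prop}\label{main.p1}
There are a neighborhood $U$ of $a$ in $Y$ and a morphism $\Omega\colon U\times(\A^2\setminus\{0\})\to Y$, homogeneous of positive degree in the coordinates $(t_0,t_1)$ of $\A^2$, such that $\Omega(u;1,0)=u$ for all $u\in U$ and $\ell_1\big(\partial_{t_1}\Omega(a;1,0)\big)\ne0$.
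\end{prop}

\begin{proof}
By Lemmas \ref{pol.l1} and \ref{main.l1} the space $\cG_{N_0}$ contains a good map. Let $H$, $y$ and $\pi$ be given by Proposition \ref{pol.p1}. Put
\[
P=F\circ H,\qquad B=\pi^{-1}(B_1),\qquad\Sigma=\bar H^{-1}(\hat Z).
\]
The system $P$ has type $(ed_1,\ldots,ed_r,e,e)$, and the sum of these degrees is $\kappa$. The point $y$ is $N_0$-regular for $P$ and $P(y)=c(0)$. By Proposition \ref{pol.p1}(ii) and the inequality $N_0>\kappa$ the codimension of $B$ is greater than $\kappa$. The vector $\bar H(\alpha y+\beta z)$ is the homogenization of $\pi(z)$ in degree $e$, so condition ($*$) of Proposition \ref{lif.p1} follows from Lemma \ref{main.l2}.

Let $Q$, $\delta_0$ and $\Gamma$ be given by Proposition \ref{lif.p1} and put $\Omega=H\circ\Gamma$. This is a vector of binary forms of degree $eq$ over $R$ with $\Omega(1,0)=x$ and $F_1(\Omega)=\ldots=F_r(\Omega)=0$. Thus, it defines a morphism $U\times\A^2\to\hat X$ for some neighborhood $U$ of $a$. The condition $\Omega\in\hat Z$ defines a closed subset of $U\times\PP^1$, which misses $a\times\PP^1$ by Proposition \ref{lif.p1}(ii). Shrinking $U$ we make this subset empty.

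Finally, $(\ell_1/\ell_0)(\Omega(a;1,t_1))=\bar\eps+\bar\eps^{\,e}$, where
\[
\bar\eps=\bar\delta_0\,\bar Q'(1/t_1)/\bar Q(1/t_1)=q\bar\delta_0t_1+O(t_1^2).
\]
By Formula \eqref{main.eq1} we get $\ell_1\big(\partial_{t_1}\Omega(a;1,0)\big)=q\bar\delta_0\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main.t1}]
Let $\Omega$ be as in Proposition \ref{main.p1} and let $k>0$ be its degree. To obtain the radial direction we use two affine charts of the same complete curve, as in the two-orbit argument of \cite{KZ23b}, \cite{AKZ24} and \cite{Kal24}. Namely, the lines $(1,t)$ and $(1+t,t)$ in $\A^2$ avoid the origin. Hence,
\[
(u,t)\mapsto\Omega(u;1,t)\qquad\text{and}\qquad(u,t)\mapsto\Omega(u;1+t,t)
\]
are local sprays on $Y$ near $a$. By Euler's identity their velocities at $a$ differ by $ka$. So the span of the velocities of all local sprays near $a$ contains the vector $a$.

If this span were a proper subspace of $T_aY$, then it would lie in the kernel of a form $\ell_1$ as in Formula \eqref{main.eq1}. This contradicts Proposition \ref{main.p1} applied to that form. Since $a\in Y$ is arbitrary, $Y$ is elliptic by Proposition \ref{pre.p1}. The projection $Y\to X\setminus Z$ has local sections, so $X\setminus Z$ is elliptic by Corollary \ref{pre.c1}.
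\end{proof}

Theorem \ref{int.t3} is the case $\Sing X=\emptyset$. For smooth varieties one does not even need to assume that $X$ is a complete intersection.

\begin{cor}\label{main.c1}
For every $d$ all smooth projective varieties of degree $d$ and sufficiently large dimension are elliptic.
\end{cor}

\begin{proof}
Let $\PP^n$ be the linear span of such a variety $X$ and let $r$ be the codimension of $X$ in it. Then $r\le d-1$, and we can suppose that $r\ge1$. By \cite[Corollary 3]{BEL91} a smooth subvariety of $\PP^n$ of degree $d$ and codimension $r$ with $2rd\le n$ is a complete intersection. So for $\dim X\ge2d(d-1)$ the variety $X$ is a complete intersection of one of finitely many multidegrees, and Theorem \ref{main.t1} applies.
\end{proof}

\begin{cor}\label{main.c2}
Let $W\subset\A^n$ be given by $r$ polynomials that are homogeneous of degrees $\bd=(d_1,\ldots,d_r)$ for some positive integer weights of the coordinates. Suppose that their Jacobian matrix has rank $r$ on $W\setminus\{0\}$ and that $\dim W\ge N(\bd)$. Then $W\setminus\{0\}$ is elliptic. In particular, a cyclic cover of $\PP^m$ branched along a smooth hypersurface of degree $d$ is elliptic for $m\ge N(d)$.
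\end{cor}

\begin{proof}
Let $\omega_i$ be the weight of the coordinate $x_i$ and let $M=N(\bd)+r$. Define $\varphi\colon\A^{2nM}\to\A^n$ by $x_i=\sum_{l=1}^My_{il}z_{il}^{\omega_i-1}$. This morphism is flat, and its critical locus $K$ is a cone of codimension at least $M$ (or is empty). It has a section disjoint from $K$, given by $y_{i1}=x_i$, $z_{i1}=1$ and zero in the other coordinates.

The scheme $\varphi^{-1}(W)$ is the cone over a complete intersection of multidegree $\bd$. It is smooth outside its intersection with $K\cup\varphi^{-1}(0)$, and this intersection has codimension at least $N(\bd)$ in it. By Theorem \ref{main.t1} the variety $\varphi^{-1}(W\setminus\{0\})\setminus K$ is elliptic. By Corollary \ref{pre.c1} so is $W\setminus\{0\}$.

For the cyclic cover with equation $y^k=G(x_0,\ldots,x_m)$ take for $W$ the affine hypersurface with this equation, where $y$ has weight $d/k$. The projection of $W\setminus\{0\}$ onto the cover has the local sections $x_i=1$, and Corollary \ref{pre.c1} applies once more.
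\end{proof}

Every smooth hypersurface of degree $d$ in $\PP^n$ is unirational for $n\ge2^{d!}$ \cite{BR21}, while our recursion for $N(d)$ gives a far larger bound. This suggests the following.\\

{\bf Question 2.} {\em Is every smooth hypersurface of degree $d$ in $\PP^n$ elliptic for $n\ge2^{d!}$?}

\end{document}
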